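\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\bp}{\mathbf p}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfv}{\mathsf v}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
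\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Poincar\'e series of Green metrics]{Meromorphic continuation and exponential error terms for Green metrics on hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-elementary hyperbolic group and let $d_\mu$ be the Green metric of a finitely supported admissible random walk on $\Gamma$. We prove that the Poincar\'e series of $d_\mu$ extends meromorphically to the whole complex plane. We also prove that, on every such group, there is a dense set of random walks, stable under small perturbations, for which the ball of radius $R$ has $Ce^R+O(e^{(1-\delta)R})$ elements. Neither result assumes that $\Gamma$ acts on a manifold or is linear. The Green function is written as a matrix coefficient of a product of Hilbert--Schmidt operators. The error term comes from Dolgopyat's argument, at a scale set by a slowly decaying mode of this product.
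\end{abstract}

\maketitle

\section{Introduction and statement of results}

A random walk gives a hyperbolic group a metric that resembles, at infinity, the distance of a negatively curved manifold. Let $\Gamma$ be a non-elementary hyperbolic group with identity $o$. A probability measure $\mu$ on $\Gamma$ is \emph{admissible} if its support generates $\Gamma$ as a semigroup. Its \emph{Green function} and \emph{Green metric} are
\[
G(x,y)=\sum_{n\ge0}\mu^{*n}(x^{-1}y),\qquad d_\mu(x,y)=-\log\frac{G(x,y)}{G(o,o)} .
\]
Thus $e^{-d_\mu(x,y)}$ is the probability that the walk started at $x$ ever visits $y$. For finitely supported symmetric $\mu$, the metric $d_\mu$ is hyperbolic and quasi-isometric to a word metric \cite{BHM11}. We allow non-symmetric $\mu$ as well. The \emph{Poincar\'e series} and the \emph{orbital counting function} are
\[
\eta_\mu(s)=\sum_{x\in\Gamma}e^{-s\,d_\mu(o,x)},\qquad \mathcal N_\mu(R)=\#\{x\in\Gamma:d_\mu(o,x)\le R\}.
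\]
The series converges for $\Re s>1$. Cantrell \cite{Can22} raised the problem of describing its domain of analyticity, and reached the line $\Re s=1$. Our first result continues it to the whole plane.

\begin{mainthm}\label{thm:A}
For every finitely supported admissible $\mu$ on a non-elementary hyperbolic group, $\eta_\mu$ extends to a meromorphic function on $\CC$. It has a simple pole with positive residue at $s=1$.
\end{mainthm}

We say that $\mu$ has an \emph{exponential error term} if there are $C,\delta>0$ with
\begin{equation}\label{eq:count}
\mathcal N_\mu(R)=Ce^{R}+O\big(e^{(1-\delta)R}\big).
\end{equation}
In that case $s=1$ is the only pole of $\eta_\mu$ in $\Re s>1-\delta$. Our second result says that such measures are dense on every group.

\begin{mainthm}\label{thm:B}
Let $\nu$ be a finitely supported admissible measure on a non-elementary hyperbolic group, and let $\eps>0$. There is a finitely supported admissible $\mu$, symmetric if $\nu$ is, with the following properties.
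\begin{enumerate}
\item[(1)] $\|\mu-\nu\|_{\ell^1}<\eps$, and $|d_\mu-d_\nu|\le\eps\,d_\nu+C$ for some $C$.
\item[(2)] $\mu$ has an exponential error term.
\item[(3)] For each finite set $\Omega\supset\operatorname{supp}\mu$, every probability measure on $\Omega$ that is close enough to $\mu$ has an exponential error term.
\end{enumerate}
\end{mainthm}

\begin{rem}[Examples]
Some restriction on $\mu$ is necessary. For simple random walk on the free group of rank $k$ we have $d_\mu(o,x)=|x|\log(2k-1)$, so $e^{-R}\mathcal N_\mu(R)$ does not converge. We do not know whether \eqref{eq:count} holds for \emph{every} finitely supported admissible $\mu$ when $\Gamma$ is one-ended.

Both theorems apply to hyperbolic groups that are not linear \cite{Kap05}. By \cite[Thm.~8.1]{CMR26}, Green metrics of finitely supported symmetric walks are dense, for the symmetrized Thurston distance, among the left-invariant hyperbolic metrics quasi-isometric to a word metric. By (1), so are those that satisfy \eqref{eq:count}.
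\end{rem}

\smallskip\noindent\textbf{Context.}
For closed hyperbolic surfaces, the continuation of the Poincar\'e series goes back to Huber and uses the Laplacian. For surfaces of variable negative curvature it is due to Dang and Rivi\`ere \cite{DR20}, and the exponential error term is due to Pollicott and Sharp \cite{PS98}, who use Dolgopyat's estimate \cite{Dol98}. For Anosov subgroups of semisimple groups, Edwards, Lee and Oh \cite{ELO26} obtain exponential error terms from a mixing theorem of Chow and Sarkar. In all these cases the group acts on a finite-dimensional manifold and the length comes from a smooth cocycle.

No such structure is available for a Green metric. The Martin kernel is H\"older continuous on the boundary \cite{INO08}, but H\"older continuity controls transfer operators only in a strip \cite[Ch.~10]{PP90}. The closest earlier work is \cite{Can22}. For symmetric $\mu$, and $\Gamma$ not virtually free, it shows that $\eta_\mu$ is analytic on $\{\Re s\ge1\}\setminus\{1\}$ and that $\mathcal N_\mu(R)\sim Ce^R$. Under a Diophantine condition on two translation lengths, it gives the relative error $O(R^{-\kappa})$ for some $\kappa>0$.

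\smallskip\noindent\textbf{Relation to earlier methods.}
On free groups, Derriennic \cite{Der75} factored the Green function through finite barriers. Infinite barriers, and $\ell^2$ bounds between them, are used by Gou\"ezel and Lalley \cite{GL13,Gou14}, who also study sums of Green functions by transfer operators on finite and infinite paths. Transfer operators on holomorphic functions are due to Ruelle \cite{Rue76}, and to Mayer \cite{May80} for domains in Banach spaces. The cancellation argument is Dolgopyat's. Tsujii and Zhang \cite{TZ23} run it at a scale that depends on the point. Khoule, Manso, Ndiaye and War \cite[\S7]{KMNW25} do so with a stopping-time partition into cylinders, and we use a partition of that kind.

\smallskip\noindent\textbf{Strategy.}
There are three ingredients.
\begin{enumerate}
\item \emph{Compactness in place of smoothness.} We cut a geodesic by walls. The first-entrance kernels from one wall to a later one are compact operators, and they contract projectively. So the Martin cocycle is the restriction of a holomorphic cocycle over compact contractions of a domain in a Hilbert space.
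\item \emph{A criterion in terms of cross ratios.} Let $m(w)$ be the largest logarithmic cross ratio of $G$ among geodesics that share a segment $w$. If $m(w)$ decays in a regular way as $w$ grows, Dolgopyat's argument works at frequency $b$ on the cylinders with $m(w)\asymp1/|b|$.
\item \emph{Slow modes.} The difficulty is to bound $m(w)$ from below, since $m(w)$ measures a $2\times2$ minor of $G$ and the operators are not invertible. We replace $\nu$ by $(1-\alpha)\nu+\alpha\nu^{*N}$. Its Green function is a combination of the resolvents $(1-z\nu)^{-1}$, and two of the values of $z$ are close to $e^{\pm2\pi i/N}$. They give a dominated plane on which the operators are invertible. Cross ratios at infinity do not detect this plane, but they do after a suitable small perturbation.
\end{enumerate}

\smallskip\noindent\textbf{Roadmap.}
Section~\ref{sec:prelim} fixes the coding. Section~\ref{sec:cross} constructs the operators, and Section~\ref{sec:A} proves Theorem~\ref{thm:A}. Section~\ref{sec:dolg} derives \eqref{eq:count} from a condition on $m(w)$. Section~\ref{sec:models} reduces that condition to linear algebra, Section~\ref{sec:slow} verifies it, and Section~\ref{sec:B} proves Theorem~\ref{thm:B}.

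\section{Preliminaries}\label{sec:prelim}

This section recalls Ancona's inequality, the Cannon coding and the stability of dominated splittings.

\medskip\noindent\textbf{Notation.}
Fix a finite symmetric generating set, with word length $|x|$, distance $d$ and Gromov product $(x|y)_z$. Fix $K_0$ such that $(x|x'')_z\ge\min\{(x|x')_z,(x'|x'')_z\}-K_0$ for all points. We write $G(x)=G(o,x)$, and $\delta_x$ for a Dirac mass. Constants $C,c>0$ and $\theta\in(0,1)$ may change from line to line, and $A\asymp B$ means $C^{-1}B\le A\le CB$. The shift is $\sigma$, and $\phi_n=\sum_{j<n}\phi\circ\sigma^j$.

\subsection{The Green function}
Replacing $\mu$ by a convex combination of $\mu$ and $\delta_o$ multiplies $G$ by a constant and preserves $d_\mu$. So we always assume $\mu(o)>0$. Then the Markov operator has norm less than $1$ on $\ell^2(\Gamma)$, by Kesten's theorem \cite{Kes59} applied to the convolution of $\mu$ with its reflection. Hence $G\in\ell^2(\Gamma)$ and $G(x)\le Ce^{-c|x|}$.

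By admissibility, moving $x$ or $y$ a bounded distance changes $G(x,y)$ by a bounded factor. With this remark, Ancona's inequality (\cite{Anc88}, see \cite[Thm.~1.2]{Gou15}) takes the following form: for every $K$,
\begin{equation}\label{eq:ancona}
G(x,z)\asymp G(x,y)\,G(y,z)\qquad\text{whenever }(x|z)_y\le K .
\end{equation}

\subsection{The coding}
By Cannon's theorem \cite{Can84}, \cite[Ch.~9]{GH90}, there is a finite directed graph, with edges labelled by generators and all vertices reachable from a vertex $*$, with the following properties. Every path $v$ spells a geodesic word, representing an element $\bar v$, and $v\mapsto\bar v$ is a bijection from the paths starting at $*$ onto $\Gamma$. Paths may be empty. It follows that distinct paths starting at any given vertex represent distinct elements.

Let $L$ be a multiple of the periods of all strongly connected components of the graph. A \emph{letter} is a path of length $L$. A \emph{word} $w$ is a composable sequence of letters, and $|w|$ is the number of its letters. A \emph{component} $\cC$ is a maximal nonempty set of letters that lie on a common closed word. By the choice of $L$, its one-sided and two-sided shifts $\Sigma_\cC$ and $X_\cC$ are topologically mixing.

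A component is \emph{large} if it has more than one letter. A vertex is \emph{large} if, for some $c>0$ and infinitely many $k$, it is the base of at least $e^{ck}$ closed paths of length $k$. This last notion does not involve $L$. The letters of a large component start at large vertices.

\subsection{Gaps}
A \emph{cocycle} $A$ assigns a Hilbert space $\mathcal H_a$ to each letter and a bounded operator $A_{aa'}:\mathcal H_a\to\mathcal H_{a'}$ to each word $aa'$. Operators act on row vectors from the right, and column vectors are linear functionals. For $\omega\in X_\cC$ put $A_n(\omega)=A_{\omega_0\omega_1}\cdots A_{\omega_{n-1}\omega_n}$.

We say that $A$ has a \emph{gap of index $k$ at level $\psi\in C(X_\cC)$} if there is a norm-continuous invariant family of projections $\Pi(\omega)$ of rank $k$ such that, for unit vectors $p$,
\[
\|pA_n(\omega)\|\ge C^{-1}e^{\psi_n(\omega)+cn}\ \text{ on the range},\qquad
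\|pA_n(\omega)\|\le Ce^{\psi_n(\omega)-cn}\ \text{ on the kernel}.
\]

\begin{lemma}\label{lem:gap}
All cocycles close to $A$ have a gap of the same index at the same level, with uniform constants. The projections depend continuously on the cocycle, and holomorphically along holomorphic families, uniformly in $\omega$.
\end{lemma}

This is the classical roughness of exponential dichotomies \cite[Ch.~6]{CL99}. The weighted shift $f\mapsto(e^{-\psi}fA_1)\circ\sigma^{-1}$ on continuous sections has no spectrum on the unit circle, and $\Pi$ is its Riesz projection.

\section{Walls and crossing operators}\label{sec:cross}

This section factors the Green function along a word. The output is Proposition~\ref{prop:cross}: the factors are compact, and their products are exponentially close to rank one.

\subsection{Walls}
Fix an integer $\rho\ge1$ and take $L>2\rho+4K_0$. For a word $w=a_0\cdots a_n$ put $o_{-1}=\bar a_0^{-1}$, $o_0=o$ and $o_j=\bar a_1\cdots\bar a_j$. Define
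\[
B_j=\{y:d(y,o_{j-1})-d(y,o_j)>0\},\qquad Z_j=\{y:0<d(y,o_{j-1})-d(y,o_j)\le2\rho\}.
\]
The \emph{wall} $Z_j$ is nonempty, and $Z_{a_j}:=o_j^{-1}Z_j$ depends only on the letter $a_j$. A trajectory with steps of length at most $\rho$ can enter $B_j$ only at a point of $Z_j$.

\begin{lemma}\label{lem:walls}
\begin{enumerate}
\item[(i)] $B_{j+1}\subset B_j\setminus Z_j$.
\item[(ii)] If $y\notin B_{j+1}$ and $y'\in B_{j+2}$, then $(y|y')_{o_j}\le L$.
\item[(iii)] If $i<j$ and $y'\in B_j$, then $(o_i|y')_{o_j}\le L$.
\end{enumerate}
\end{lemma}

\begin{proof}
All Gromov products are based at $o_j$.

(i) For $y'\in B_{j+1}$ we have $(o_{j+1}|y')>L/2$, while $(o_{j-1}|o_{j+1})=0$. So $(o_{j-1}|y')\le K_0$, that is, $d(y',o_{j-1})-d(y',o_j)\ge L-2K_0>2\rho$.

(ii) The last inequality, for the index $j+1$, gives $(o_{j+1}|y')\ge L-K_0$. Since $(y|o_{j+1})\le L/2<L-2K_0$, we get $(y|y')\le L/2+K_0$.

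(iii) Argue in the same way from $(o_{j-1}|o_i)=L$ and $(o_{j-1}|y')<L/2$.
\end{proof}

With \eqref{eq:ancona} this gives, for $n\ge j+2$,
\begin{equation}\label{eq:three}
G(y,y')\asymp G(y,o_j)\,G(o_j,o_n)\,G(o_n,y')\qquad(y\notin B_{j+1},\ y'\in B_n).
\end{equation}

\subsection{Crossing operators}
A \emph{kernel} is a function $P:\Gamma\to\CC^{q\times q}$, supported in the ball of radius $\rho$, such that the operator with entries $P(x^{-1}y)$ has norm less than $1$ on $\ell^2(\Gamma;\CC^q)$. The weight of a trajectory is the ordered product of the values of $P$ on its steps. For $x\notin B$, let $F_B(x,y)$ be the total weight of the trajectories from $x$ to $y\in B$ that meet $B$ only at their last point. This sum converges in operator norm and is holomorphic in $P$.

The \emph{crossing operator} of $w=a_0\cdots a_n$ is
\[
M_w(P)=F_{B_n}\big|_{Z_0\times Z_n}:\ \ell^2(Z_{a_0};\CC^q)\to\ell^2(Z_{a_n};\CC^q),
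\]
and it is the identity if $n=0$. By Lemma~\ref{lem:walls}(i), we may split each trajectory at its first entrances into $B_1,\dots,B_n$. So $M_w=M_{a_0a_1}\cdots M_{a_{n-1}a_n}$, and $M$ is a cocycle.

For the rest of this section $P=\mu$, and $\rho$ bounds the support of $\mu$. Let $uav$ be a path in which $a$ is a letter, and let $B_0$ be the half-space of the word $a$. Define a row and a column in $\ell^2(Z_a)$ by
\[
r_{u,a}=F_{B_0}\big((\ov{ua})^{-1},\cdot\big),\qquad g_{a,v}=G(\cdot,\bar v).
\]
We write $r_a$ and $g_a$ when $u$ or $v$ is empty. The same splitting gives
\begin{equation}\label{eq:factor}
G(\ov{uav})=r_{u,a}\,g_{a,v},\qquad r_{u,a_0}M_w=r_{ua_0\cdots a_{n-1},a_n},\qquad M_wg_{a_n,v}=g_{a_0,a_1\cdots a_nv}.
\end{equation}

\begin{prop}\label{prop:cross}
The operator $M_w$ is Hilbert--Schmidt if $|w|\ge3$. Moreover
\[
\|M_w\|\asymp G(\bar w),\qquad\|r_{u,a}\|\le CG(\bar u),\qquad\|g_{a,v}\|\le CG(\bar v),
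\]
and for all rows $p,p'$ and columns $g,g'$ of norm at most $1$,
\begin{equation}\label{eq:det}
\big|(pM_wg)(p'M_wg')-(pM_wg')(p'M_wg)\big|\le C\theta^{|w|}\|M_w\|^2 .
\end{equation}
\end{prop}

\begin{proof}
We may assume $n\ge2$. Let $G_w$ and $G_Z$ be the restrictions of $G$ to $Z_0\times Z_n$ and $Z_n\times Z_n$. Then $G_w=M_wG_Z$. For $f\in\ell^2(\Gamma)$ and $f'=Gf$,
\[
\Re\langle Gf,f\rangle=\Re\langle f',(1-P)f'\rangle\ge\tfrac14(1-\|P\|)\|f\|^2 .
\]
So $G_Z$ is invertible, and the singular values of $M_w$ and $G_w$ are comparable. By \eqref{eq:three} and $G\in\ell^2(\Gamma)$, the operator $G_w$ is Hilbert--Schmidt and $\|G_w\|\asymp G(o_0,o_n)\asymp G(\bar w)$. The bounds on $r$ and $g$ follow from \eqref{eq:factor}. The left side of \eqref{eq:det} is at most the product of the two largest singular values of $M_w$. So it remains to approximate $G_w$ by an operator of rank one, with error $C\theta^nG(\bar w)$.

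Put $h=G(\cdot,o_n)$, and consider the Doob transform of the walk by $h$. Started in $Z_0$, it reaches $o_n$ almost surely, and its first entrance points $Y_j\in Z_j$ into the sets $B_j$ form a Markov chain. From a point $y$ it visits $o_j$ with probability
\[
\frac{G(y,o_j)\,h(o_j)}{G(o)\,h(y)} .
\]
Let $j+k\le n-2$. For $y\in Z_j$ this probability is at least some $c_0>0$, by \eqref{eq:three}. For $y\in Z_{j+k}$ it is at most $CG(o_{j+k},o_j)G(o_j,o_{j+k})$, by \eqref{eq:three} and Lemma~\ref{lem:walls}(iii). Fix $k$ so that this is at most $c_0/2$.

From any point of $Z_j$, the process then visits $o_j$ before entering $B_{j+k}$ with probability at least $c_0/2$. So the laws of $Y_{j+k}$ given $Y_j$ all dominate one measure of mass $c_0/2$. Consequently $k$ steps of the chain reduce the oscillation of a function by the factor $1-c_0/2$.

Fix $y'\in Z_n$ and $y_0\in Z_0$, and put $f=G(\cdot,y')/h$. Then $f(y)=\mathbb E_yf(Y_{n-2})$ on $Z_0$, and $0\le f\le CG(o_n,y')$ on $Z_{n-2}$ by \eqref{eq:three}. Hence, for $y\in Z_0$,
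\[
\Big|G(y,y')-h(y)\frac{G(y_0,y')}{h(y_0)}\Big|\le C\theta^n\,G(y,o_0)\,G(o_0,o_n)\,G(o_n,y').
\]
The right side has Hilbert--Schmidt norm at most $C\theta^nG(\bar w)$.
\end{proof}

By \eqref{eq:ancona}, \eqref{eq:factor} and \eqref{eq:det} we recover the strong Ancona inequality (compare \cite{INO08,Gou14}). For composable paths, with $w$ of length $l$,
\begin{equation}\label{eq:strong}
\Big|\log\frac{G(\ov{uwv})\,G(\ov{u'wv'})}{G(\ov{uwv'})\,G(\ov{u'wv})}\Big|\le C\theta^{l}.
\end{equation}
This statement no longer involves $\rho$ or $L$.

\begin{cor}\label{cor:gap1}
Over each $X_\cC$ the cocycle $M(\mu)$ has a gap of index $1$. The range of the projection is spanned by $\sfp(\omega)$ and its kernel is the annihilator of $\sfv(\omega)$, where
\[
\sfp(\omega)=\lim_{n\to\infty}\frac{r_{\omega_{-n}}M_{\omega_{-n}\cdots\omega_0}}{G(\ov{\omega_{-n}\cdots\omega_0})},\qquad
\sfv(\omega)=\lim_{n\to\infty}\frac{M_{\omega_0\cdots\omega_n}g_{\omega_n}}{G(\ov{\omega_0\cdots\omega_n})}.
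\]
\end{cor}

\begin{proof}
The rows in the first sequence pair to $1$ with $g_{\omega_0}$, and the columns in the second pair to $1$ with $r_{\omega_0}$. So both sequences are uniformly Cauchy by \eqref{eq:det}. We have $\sfp(\omega)M_1(\omega)=e^{\ell(\omega)}\sfp(\sigma\omega)$ with $\ell$ continuous, and similarly for $\sfv$. By \eqref{eq:ancona},
\[
\sfp(\omega)M_n(\omega)\sfv(\sigma^n\omega)\asymp\|M_n(\omega)\|\asymp e^{\ell_n(\omega)}.
\]
If $p'\sfv(\omega)=0$, then \eqref{eq:det} with $p=\sfp(\omega)$ and $g=\sfv(\sigma^n\omega)$ gives $\|p'M_n(\omega)\|\le C\theta^ne^{\ell_n(\omega)}\|p'\|$. This is a gap at level $\ell-c$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

This section expresses $\eta_\mu$ through the resolvent of an entire family of compact operators.

\smallskip\noindent\emph{Step 1: the domain.} For each letter $a$, let $\mathcal P_a$ be the set of rows $r_{u,a}/G(\ov{ua})$, over all paths $u$ that can precede $a$. It is a bounded subset of the complex affine hyperplane $\{p:pg_a=1\}$. Let $U_a$ be its open $\eps$-neighbourhood in that hyperplane. For $p_0\in\mathcal P_a$ and any path $v$ following $a$,
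\[
p_0g_{a,v}=G(\ov{uav})/G(\ov{ua})\asymp G(\bar v)\ge c\|g_{a,v}\|.
\]
So we can fix $\eps$ such that $|pg_{a,v}-p_0g_{a,v}|\le\frac12p_0g_{a,v}$ for all $v$ whenever $\|p-p_0\|<\eps$. The principal logarithm of $pg_{a,v}$ is then bounded and holomorphic on $U_a$.

\smallskip\noindent\emph{Step 2: compact contractions.} For a word $v$ following $a$, with last letter $a'$, put $T_vp=pM_{av}/(pg_{a,v})$. By \eqref{eq:factor}, $T_v\mathcal P_a\subset\mathcal P_{a'}$. Apply \eqref{eq:det} to the rows $p_0$ and $p-p_0$, the column $g_{a'}$ and an arbitrary second column. This gives
\[
\|T_vp-T_vp_0\|\le C\theta^{|v|}\|p-p_0\|\qquad(p_0\in\mathcal P_a,\ \|p-p_0\|<\eps).
\]
Fix $n_0\ge2$ such that, for $|v|=n_0$, this factor is at most $\frac12$ and $|pg_{a,v}|\le\frac12$ on $U_a$. Since $M_{av}$ is compact, the closure of $T_vU_a$ is compact. It lies at distance at least $\eps/2$ from the boundary of $U_{a'}$.

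\smallskip\noindent\emph{Step 3: the operator.} Let $\mathcal B$ be the Banach space of bounded holomorphic functions on the disjoint union of the $U_a$. For $p\in U_a$ put
\[
\mathcal K_sf(p)=\sum_{|v|=n_0}(pg_{a,v})^sf(T_vp),\qquad f_s(p)=\sum_{v'}(pg_{a,v'})^s .
\]
The first sum is over words, and the second over paths of length less than $n_0L$, that follow $a$. Both $\mathcal K_s$ and $f_s\in\mathcal B$ are entire in $s$. By Cauchy's estimates, the unit ball of $\mathcal B$ is equicontinuous on the compact sets of Step~2. By the Arzel\`a--Ascoli theorem, $\mathcal K_s$ is compact. For large real $s$ its norm is less than $1$. The analytic Fredholm theorem shows that $(1-\mathcal K_s)^{-1}$ is meromorphic on $\CC$.

A path of length at least $L$ splits uniquely into a letter, some words of $n_0$ letters, and a path of length less than $n_0L$. On the sets $\mathcal P_a$ the numbers $pg_{a,v}$ are positive quotients of values of $G$, and their products telescope. So for large real $s$,
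\[
G(o)^s\eta_\mu(s)=\sum_{|x|<L}G(x)^s+\sum_{a\text{ starting at }*}G(\bar a)^s\,\big[(1-\mathcal K_s)^{-1}f_s\big]\big(r_a/G(\bar a)\big).
\]
The right side is meromorphic on $\CC$.

\smallskip\noindent\emph{Step 4: the first pole.} For $0<t\le1$ we have $\sum_xG(x)^{1+t}=\sum_n\sum_x\mu^{*n}(x)G(x)^t$. The inner sum is at least $e^{-Cnt}$, because $G\ge\mu^{*n}\ge e^{-Cn}$ on the support of $\mu^{*n}$. By Jensen's inequality it is at most $(\|\mu^{*n}\|_2\|G\|_2)^t\le Ce^{-cnt}$. So the series converges for $\Re s>1$, and $\eta_\mu(1+t)\asymp1/t$. \qed

\section{Cancellation and counting}\label{sec:dolg}

This section proves \eqref{eq:count} under a condition on the cross ratios of $G$. We use only \eqref{eq:strong} and Theorem~\ref{thm:A}, so $L$ may be any multiple of the periods.

\subsection{The temporal distance}
Let $\hat\Sigma$ be the set of all finite and infinite paths, and let $\sigma$ delete the first letter. For a finite path $\omega$ following a letter $a$ put
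\[
\tau(a\omega)=\log G(\bar\omega)-\log G(\ov{a\omega}).
\]
By \eqref{eq:strong}, $\tau$ extends to infinite paths, and $|\tau(\omega)-\tau(\omega')|\le C\theta^k$ if $\omega$ and $\omega'$ share their first $k\ge1$ letters. For a function $f$ on $\hat\Sigma$ or $\Sigma_\cC$, let $\|f\|$ be $\|f\|_\infty$ plus the best constant in such an estimate.

Fix a component $\cC$. A \emph{past} of a word is a left-infinite word $\xi$ in $\cC$ that can precede it, and $\xi^k$ denotes the last $k$ letters of $\xi$. Let $[w]\subset\Sigma_\cC$ be the cylinder of $w$. For $\omega,\omega'$ with the same first letter put
\[
D_\xi(\omega,\omega')=\lim_{k\to\infty}\big(\tau_k(\xi^k\omega)-\tau_k(\xi^k\omega')\big),\qquad
\Delta(\xi,\xi';\omega,\omega')=D_\xi(\omega,\omega')-D_{\xi'}(\omega,\omega').
\]
The \emph{temporal distance} $\Delta$ is additive in each pair of variables, and $e^{-\Delta}$ is a limit of the cross ratios in \eqref{eq:strong}. Also $\Delta(\xi,\xi';u\omega,u\omega')=\Delta(\xi u,\xi'u;\omega,\omega')$. For a nonempty word $w$ in $\cC$ put
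\[
m(w)=\sup\big\{|\Delta(\xi,\xi';\omega,\omega')|:\ \xi,\xi'\text{ pasts of }w,\ \omega,\omega'\in[w]\big\}.
\]
Then $m(uwv)\le m(w)\le C\theta^{|w|}$.

\begin{definition}
The measure $\mu$ is \emph{uniformly non-integrable} on $\cC$ if there are $c_1,\theta\in(0,1)$ and $C$ such that, for all words $wa$ and $uwv$ in $\cC$ with $w$ nonempty and $a$ a letter,
\begin{equation}\label{eq:UNI}
m(wa)\ge c_1m(w)>0,\qquad m(uwv)\le C\theta^{|u|+|v|}m(w).
\end{equation}
\end{definition}

We enlarge $\theta$ so that one value serves in \eqref{eq:UNI} and in the norm. Put $\cL_{s,a}f(\omega)=e^{-s\tau(a\omega)}f(a\omega)$ if $a$ can precede $\omega$, and $0$ otherwise. Let $\cL_{s,\cC}=\sum_{a\in\cC}\cL_{s,a}$. Since $\eta_\mu(s)<\infty$ for $s>1$, the pressure of $-\tau$ on $\Sigma_\cC$ is at most $0$. It is negative if $\cC$ is not large. The usual distortion estimate \cite[Prop.~2.1]{PP90} gives, for $|\Re s-1|\le\frac12$,
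\begin{equation}\label{eq:LY}
\|\cL_{1,\cC}^n1\|_\infty\le C,\qquad\|\cL_{s,\cC}^nf\|\le Ce^{C|\Re s-1|n}\big(|s|\,\|f\|_\infty+\theta^n\|f\|\big).
\end{equation}

\subsection{Dolgopyat's estimate}

\begin{prop}\label{prop:dolg}
Let $\mu$ be uniformly non-integrable on $\cC$. For every real $b\ne0$ there are $C_b$ and $\lambda_b<1$ with $\|\cL_{1+ib,\cC}^n\|\le C_b\lambda_b^n$ on $\hat\Sigma$. For large $|b|$ one can take $C_b=C|b|^C$, and $\lambda_b$ independent of $b$.
\end{prop}

\begin{proof}
In Steps 1--4 we work on $\Sigma_\cC$.

\emph{Step 1: normalization.} For each letter $a$ choose a past $\xi_a$ and a point $\omega^a\in[a]$. Put $\chi=D_{\xi_a}(\cdot,\omega^a)$ on $[a]$, and $\tilde\tau=\tau+\chi-\chi\circ\sigma$. If $\omega,\omega'\in[a]$ and $u$ has $k$ letters, the first being $a'$, then
\begin{equation}\label{eq:straight}
\tilde\tau_k(u\omega)-\tilde\tau_k(u\omega')=\Delta(\xi_{a'}u,\xi_a;\omega,\omega').
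\end{equation}
By the Ruelle--Perron--Frobenius theorem \cite[Thm.~2.2]{PP90}, $\cL_{1+ib,\cC}$ is conjugate, up to a constant factor at most $1$, to
\[
\cT_bf(\omega)=\sum_{a}e^{(\phi-ib\tilde\tau)(a\omega)}f(a\omega).
\]
Here $\|\phi\|<\infty$, $\cT_01=1$, and the dual of $\cT_0$ fixes a Gibbs measure $\mathsf m$. The conjugating multiplier and its inverse have norm $O(1+|b|)$.

\emph{Step 2: cells and the cone.} Let $|b|$ be so large that $|b|m(a)>1$ for all letters. Call $w$ \emph{small} if $|b|m(w)\le1$, and a \emph{cell} if moreover no proper prefix is small. The cells give a finite partition of $\Sigma_\cC$, and each satisfies $c_1\le|b|m(w)\le1$.

For small $w$ put $\mathsf d(w)=|b|m(w)+\theta^{|w|}\le2$. Consider the cone of pairs $(f,H)$ with $H>0$, $|f|\le H$ and
\[
|f(\omega)-f(\omega')|\le E\,\mathsf d(w)H(\omega),\qquad|\log H(\omega)-\log H(\omega')|\le E\,\mathsf d(w)
\]
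for all small $w$ and $\omega,\omega'\in[w]$.

Let $u$ have $n_0$ letters. By \eqref{eq:straight}, the function $(\phi-ib\tilde\tau)_{n_0}(u\,\cdot)$ varies on $[w]$ by at most $C_1\mathsf d(w)$, with $C_1$ independent of $n_0$ and $b$. Put $C_2=C_1e^{2C_1}$ and $E=4C_2+2$. The word $uw$ is small. By \eqref{eq:UNI}, $E\,\mathsf d(uw)\le\eps_0\,\mathsf d(w)$, where $\eps_0=CE\theta^{n_0}$. We take $n_0$ large, independently of $b$, and in particular $\eps_0\le\frac14$. Term by term we get
\begin{equation}\label{eq:cone}
|\cT_b^{n_0}f(\omega)-\cT_b^{n_0}f(\omega')|\le(2C_2+\eps_0)\,\mathsf d(w)\,\cT_0^{n_0}H(\omega).
\end{equation}
Also, the logarithm of each term of $\cT_0^{n_0}H$ varies on $[w]$ by at most $(C_1+\eps_0)\mathsf d(w)$.

\emph{Step 3: cancellation.} Let $w$ be a cell. Choose $\xi,\xi'$ and $\omega^1,\omega^2\in[w]$ with $c_1/2\le|b\Delta(\xi,\xi';\omega^1,\omega^2)|\le1$. Let $u,u'$ consist of the last $n_0$ letters of $\xi,\xi'$, and let $\omega^i\in[wv_i]$ with $|v_i|=n_0$. Put
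\[
\Theta(\omega)=b\big(\tilde\tau_{n_0}(u\omega)-\tilde\tau_{n_0}(u'\omega)\big).
\]
By \eqref{eq:straight}, an increment of $\Theta$ is a value of $b\Delta$ for two pasts ending in $u$ and $u'$. Replacing these pasts by $\xi,\xi'$ costs at most $|b|m(uw)+|b|m(u'w)$. Moving $\omega^i$ within $[wv_i]$ costs at most $|b|m(wv_i)$. By \eqref{eq:UNI} these errors are $O(\theta^{n_0})$. Hence
\begin{equation}\label{eq:osc}
c_1/3\le|\Theta(\omega)-\Theta(\omega')|\le2\qquad(\omega\in[wv_1],\ \omega'\in[wv_2]).
\end{equation}
In particular $u\ne u'$. Let $F,F'$ be the terms of $\cT_b^{n_0}f$ indexed by $u,u'$, and let $Y,Y'$ be the corresponding terms of $\cT_0^{n_0}H$.

If $|F|\le Y/2$ at one point of $[w]$, then $|F|\le3Y/4$ on $[w]$, as $\eps_0$ is small. The same holds for $F'$. In the remaining case, the arguments of $f(u\,\cdot)$ and $f(u'\cdot)$ vary by $O(\eps_0)$ on $[w]$. By \eqref{eq:osc}, the angle between $F$ and $F'$ is then at least $c_1/10$ throughout one of the two cylinders $[wv_i]$. On that cylinder $|F+F'|\le Y+Y'-c\min(Y,Y')$, and $Y/Y'$ varies by a bounded factor.

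In all cases we find $u_w\in\{u,u'\}$ and $v_w\in\{v_1,v_2\}$ such that
\[
|\cT_b^{n_0}f|\le H':=\cT_0^{n_0}(\beta H),\qquad
\beta=1-\gamma\sum_{\text{cells }w}\mathbf 1_{[u_wwv_w]} ,
\]
with $\gamma\in(0,\frac12]$ independent of $b$, $f$ and $H$.

\emph{Step 4: iteration.} A small word $w'$ begins with a cell $w$. The function $\beta(u\,\cdot)$ is constant on $[w']$ unless $|w'|<|w|+n_0$, and in that case $\mathsf d(w')\ge c_1^{n_0}$. So, after decreasing $\gamma$, its logarithm varies on $[w']$ by at most $\mathsf d(w')$. By Step~2 and $\cT_0^{n_0}H\le2H'$, the pair $(\cT_b^{n_0}f,H')$ is again in the cone.

By the Cauchy--Schwarz inequality, $H'^2\le\cT_0^{n_0}(\beta^2)\,\cT_0^{n_0}(H^2)$. The first factor is at most $1$, and at most $1-\gamma e^{-n_0\|\phi\|_\infty}$ on $[wv_w]$. This cylinder carries a fixed proportion of $\mathsf m([w])$, and the second factor varies on $[w]$ by a bounded factor. Hence $\int H'^2d\mathsf m\le(1-c)\int H^2d\mathsf m$. Starting from the constant $H=\|f\|$, we obtain $\|\cT_b^nf\|_{L^2(\mathsf m)}\le Ce^{-cn}\|f\|$. The spectral gap of $\cT_0$ now gives
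\[
|\cT_b^{2n}f|\le\cT_0^n|\cT_b^nf|\le\int|\cT_b^nf|\,d\mathsf m+Ce^{-cn}\|\cT_b^nf\|\le C|b|\,e^{-cn}\|f\| .
\]

For a fixed $b\ne0$, the spectral radius of $\cT_b$ is less than $1$, unless $b\tilde\tau$ is continuously cohomologous to a constant modulo $2\pi$ \cite[Thm.~4.5]{PP90}. That would force all values of $b\Delta$ to lie in $2\pi\ZZ$. This is impossible, since $0<m(w)\le C\theta^{|w|}$.

\emph{Step 5: all paths.} Write $\cL=\cL_{1+ib,\cC}$, and let $\|f\|\le1$ on $\hat\Sigma$. We have bounded $\cL^nf$ on $\Sigma_\cC$, and $\|\cL^nf\|\le C(1+|b|)$ by \eqref{eq:LY}. The value $\cL^{2n}f(\omega)$ involves $\cL^nf$ only at points whose first $n$ letters lie in $\cC$. Therefore
\[
\|\cL^{2n}f\|_\infty\le C\sup_{\Sigma_\cC}|\cL^nf|+C(1+|b|)\theta^n .
\]
One more application of \eqref{eq:LY} gives the required bound for $\|\cL^{3n}f\|$.
\end{proof}

\begin{prop}\label{prop:count}
If $\mu$ is uniformly non-integrable on every large component, then it has an exponential error term.
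\end{prop}

\begin{proof}
Let $\mathbf 1_*$ be the indicator of the paths starting at $*$. For $\Re s>1$,
\[
G(o)^s\eta_\mu(s)=\sum_{v}G(\bar v)^s\sum_{n\ge0}\Big[\Big(\sum_a\cL_{s,a}\Big)^n\mathbf 1_*\Big](v),
\]
where $v$ runs over the paths of length less than $L$. A word never returns to a component that it has left, and a letter outside the components occurs in it at most once. So the sum over $n$ is a polynomial in the operators $\cL_{s,a}$ and $(1-\cL_{s,\cC})^{-1}$. The conclusion of Proposition~\ref{prop:dolg} also holds for components that are not large, because their pressure is negative. Hence $\eta_\mu$ has no pole on $\Re s=1$ other than $1$.

Let $|b|$ be large, and cut the disc of radius $r$ about $1+ib$ along the line $\Re s=1$. The function $\log\|\cL_{s,\cC}^n\|$ is subharmonic. It is at most $C\log|b|-cn$ on the diameter, and at most $C\log|b|+Crn$ on the two arcs. Seen from a point within $r/10$ of the centre, the diameter has harmonic measure at least $\frac12$ in the half-disc. For a small fixed $r$ this gives $\|\cL_{s,\cC}^n\|\le|b|^Ce^{-cn/4}$ at such points.

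By Theorem~\ref{thm:A} the poles are discrete. So there are $\delta_1>0$ and $k$ such that $1$ is the only pole in $\Re s\ge1-\delta_1$, and $\eta_\mu(s)=O(|s|^k)$ there away from $1$. Convolve $\mathcal N_\mu$ with a smooth probability density of width $t$, invert the Laplace transform and move the contour. The result is
\[
Ce^R(1+O(t))+O\big(t^{-k-2}e^{(1-\delta_1)R}\big),
\]
where $C$ is the residue at $1$. Since $\mathcal N_\mu$ is monotone, the choice $t=e^{-\delta_1R/(k+3)}$ gives \eqref{eq:count}.
\end{proof}

\section{A criterion for non-integrability}\label{sec:models}

This section shows that \eqref{eq:UNI} holds when the crossing operators have a dominated plane that the Martin kernels detect.

A \emph{model} of $\mu$ is a kernel $\bP$, together with a row $\be^*$ and a column $\be$ in $\CC^q$, such that $G=\be^*(1-\bP)^{-1}\be$. The support of $\mu$ need not lie in the ball of radius $\rho$. Write $\bM_w=M_w(\bP)$. On the wall $Z_a$ put $\mathbf r_a=\be^*F_{B_0}(\bar a^{-1},\cdot)$ and $\mathbf g_a=(1-\bP)^{-1}(\cdot,o)\be$. As in \eqref{eq:factor},
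\begin{equation}\label{eq:model}
G(\bar w)=\mathbf r_{a_0}\bM_w\mathbf g_{a_n}.
\end{equation}
We call the model \emph{regular} on $\cC$ if the following hold over $X_\cC$.
\begin{enumerate}
\item[(R1)] $\bM$ has gaps of index $1$ and $3$, at levels $\psi$ and $\psi'$ with $\psi_n\ge\psi'_n-C$.
\end{enumerate}
This gives a dominated splitting $E_1\oplus E_2\oplus E_3$, with $\dim E_1=1$, $\dim E_2=2$ and projections $\pi_i(\omega)$. Let $\bp(\omega)$ span $E_1(\omega)$, and let $\bv(\omega)\ne0$ annihilate $E_2(\omega)\oplus E_3(\omega)$.
\begin{enumerate}
\item[(R2)] For all $\omega$, the numbers $\bp(\omega)\mathbf g_{\omega_0}$ and $\mathbf r_{\omega_0}\bv(\omega)$ are non-zero.
\end{enumerate}
We normalize both to be $1$. Then $\bp$ and $\bv$ are given by the limits of Corollary~\ref{cor:gap1}, with $\mathbf r,\bM,\mathbf g$ in place of $r,M,g$. In particular $\bp(\omega)$ depends only on $(\omega_j)_{j\le0}$, and $\bv(\omega)$ only on $(\omega_j)_{j\ge0}$.
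\begin{enumerate}
\item[(R3)] For all $\omega$, the vectors $\bp(\omega')\pi_2(\omega)$ with $\omega'_0=\omega_0$ span $E_2(\omega)$, and the functionals $\bv(\omega')$ with $\omega'_0=\omega_0$ span its dual.
\end{enumerate}
By Lemma~\ref{lem:gap} and compactness of $X_\cC$, regularity is an open condition on $\bP$.

\begin{lemma}\label{lem:criterion}
If $\mu$ has a model that is regular on $\cC$, then $\mu$ is uniformly non-integrable on $\cC$.
\end{lemma}

\begin{proof}
Let $\omega\in X_\cC$ and $w=\omega_0\cdots\omega_n$. We claim that
\begin{equation}\label{eq:m}
m(w)\asymp\frac{\|\bM_w|_{E_2(\omega)}\|}{\|\bM_w|_{E_1(\omega)}\|}.
\end{equation}
This implies \eqref{eq:UNI}. Indeed, the cocycle has a bounded inverse on $E_2$, and the right side of \eqref{eq:m} is submultiplicative and at most $C\theta^n$.

By additivity of $\Delta$, we change $m(w)$ by a factor at most $4$ if we fix the first past and the first future to be those of $\omega$. Let $\bp'$ be the value of $\bp$ for the second past, at the letter $\omega_0$. Let $\bv'$ be the value of $\bv$ for the second future, at the letter $\omega_n$. With $\bp=\bp(\omega)$ and $\bv=\bv(\sigma^n\omega)$, passing to the limit in \eqref{eq:model} gives
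\[
e^{-\Delta}=\frac{(\bp\bM_w\bv)(\bp'\bM_w\bv')}{(\bp\bM_w\bv')(\bp'\bM_w\bv)}
=1+\frac{\bp'\pi_2\bM_w\bv'+\bp'\pi_3\bM_w\bv'}{\bp'\pi_1\bM_w\bv'} .
\]
Any past and any future at the same letter form a point of $X_\cC$, so the pairing of the corresponding $\bp$ and $\bv$ has modulus $\asymp1$. Hence the last denominator has modulus $\asymp\|\bM_w|_{E_1}\|$.

The spanning in (R3) is uniform, by compactness. So the supremum of $|\bp'\pi_2\bM_w\bv'|$ over $\bp'$ and $\bv'$ is $\asymp\|\bM_w|_{E_2}\|$. The term with $\pi_3$ is at most $C\theta^n\|\bM_w|_{E_2}\|$. This proves \eqref{eq:m} for large $n$. Each of the finitely many remaining words has a long extension, so it satisfies $m(w)>0$, and \eqref{eq:m} holds for it too.
\end{proof}

\section{Slow modes}\label{sec:slow}

This section constructs regular models. Throughout, $\nu$ is finitely supported and admissible, with $\mathsf h=\nu(o)>0$, and $G$ is the Green function of $\nu$. We fix $\alpha\in(0,1)$.

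\subsection{The perturbation}
For a nonempty closed path $\gamma$ and a finitely supported function $\kappa:\Gamma\to\mathbb R$ put
\[
c_\kappa(\gamma)=\lim_{j\to\infty}\frac{(G*\kappa*G)(\bar\gamma^{\,j!})}{(G*\nu*G)(\bar\gamma^{\,j!})}.
\]
To see that the limit exists, take $\rho$ bounding the supports of $\nu$ and $\kappa$. Since $G*\nu*G=\sum_nn\nu^{*n}$,
\begin{equation}\label{eq:time}
(G*G)(x)-G(x)=(G*\nu*G)(x)\ge c|x|\,G(x).
\end{equation}
Let $M_\gamma(P)$ be the product of the crossing operators around the closed word $\gamma^L$. By Corollary~\ref{cor:gap1}, it has a simple dominant eigenvalue $\lambda_\gamma(P)$ for $P$ near $\nu$. By \eqref{eq:factor}, the Green function of $\nu+t\kappa$ at $\bar\gamma^{Ln}$ is $\lambda_\gamma(\nu+t\kappa)^n(A(t)+O(\theta^n))$ for small complex $t$, with $A$ holomorphic and $A(0)\ne0$. Its derivative at $t=0$ is $(G*\kappa*G)(\bar\gamma^{Ln})$. Thus $\partial_\nu\lambda_\gamma\ne0$ by \eqref{eq:time}, the limit exists, and
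\begin{equation}\label{eq:c}
c_\kappa(\gamma)=\partial_\kappa\lambda_\gamma/\partial_\nu\lambda_\gamma .
\end{equation}
Here $\partial_\kappa$ is the derivative at $P=\nu$ in the direction $\kappa$.

\begin{lemma}\label{lem:kappa}
There is a finitely supported real $\kappa$ of total mass zero, symmetric if $\nu$ is, such that every large vertex carries two closed paths with $c_\kappa(\gamma_1)\ne c_\kappa(\gamma_2)$.
\end{lemma}

\begin{proof}
Given $x,h\in\Gamma$, let $y$ be the point of a fixed geodesic $[o,x]$ at distance $\lfloor(h|x)_o\rfloor$ from $o$. By \eqref{eq:ancona}, $G(o,h)G(h,x)\le CG(x)G(y,h)G(h,y)$. Since $\sum_hG(y,h)G(h,y)\le\|G\|_2^2$,
\begin{equation}\label{eq:sphere}
\sum_{|h|=k}G(h)G(h,x)\le C(k+1)G(x),\qquad(G*G)(x)\le C(|x|+1)G(x).
\end{equation}
Put $\kappa_h=\delta_h+\delta_{h^{-1}}$ if $\nu$ is symmetric, and $\kappa_h=\delta_h$ otherwise. Convolve the first inequality with $G$ on the left and use \eqref{eq:time}. For every closed path $\gamma_0$ this gives
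\begin{equation}\label{eq:upper}
\sum_{|h|=k}G(h)\,c_{\kappa_h}(\gamma_0)\le C(k+1).
\end{equation}

Now let $\gamma$ be a closed path of length $k$, and $h=\bar\gamma$. By \eqref{eq:ancona},
\[
G(h)\,(G*\delta_h*G)(h^n)\ge\sum_{i<n}G(h^i)G(h)G(h^{n-1-i})\ge cn\,G(h^n).
\]
The second inequality of \eqref{eq:sphere} then gives $G(h)\,c_{\kappa_h}(\gamma)\ge c/k$.

Suppose that every $c_{\kappa_h}$ is constant on the closed paths at some large vertex, and take $\gamma_0$ at that vertex. Distinct closed paths there give distinct $h$. So the left side of \eqref{eq:upper} is at least $ce^{ck}/k$ for infinitely many $k$, which is absurd. Hence each large vertex excludes only a proper subspace of the span of the $\kappa_h$. Choose $\kappa$ outside these finitely many subspaces. Subtracting a multiple of $\nu$ makes the mass zero and shifts $c_\kappa$ by a constant.
\end{proof}

We now fix $\kappa$, then $\rho$ bounding the supports of $\nu$ and $\kappa$, and then $L$. None of them depends on the integer $N$ below. Let $\cC$ be a large component.

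\subsection{The kernels $z\nu$}
Write $M_w(z)=M_w(z\nu)$. By Corollary~\ref{cor:gap1} and Lemma~\ref{lem:gap}, for $z=e^\zeta$ with $\zeta$ small this cocycle has a gap of index $1$, uniformly in $\zeta$. Its invariant vectors $\sfp(\omega,z)$ and $\sfv(\omega,z)$ are holomorphic in $z$. We normalize them by $\sfp g_{\omega_0}=\sfp\sfv=1$, and omit $z$ when it equals $1$. Then $\sfp(\omega,z)M_{\omega_0\omega_1}(z)=e^{\ell(\omega,\zeta)}\sfp(\sigma\omega,z)$, where
\begin{equation}\label{eq:taylor}
\ell(\omega,\zeta)=\ell(\omega)+T(\omega)\zeta+V(\omega)\zeta^2+O(|\zeta|^3),
\end{equation}
and $\ell,T,V$ are real and continuous.

\begin{lemma}\label{lem:TV}
For $|z|\le1$ and $|w|=n+1$ we have $\|M_w(z)\|\le e^{-c|1-z|^2n}\|M_w(1)\|$. Moreover $T_n\ge cn-C$ and $V_n\ge cn-C$.
\end{lemma}

\begin{proof}
Sum over the holding times of a trajectory. Compared with $z=1$, each step that moves is then multiplied by $\hat z=(1-\mathsf h)z/(1-\mathsf hz)$. We have
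\[
|1-\mathsf hz|^2-(1-\mathsf h)^2|z|^2=\mathsf h|1-z|^2+(1-\mathsf h)(1-|z|^2),
\]
so $|\hat z|^2\le1-\mathsf h|1-z|^2/4$. A trajectory from $Z_0$ to $Z_n$ moves at least $n$ times. Hence $|M_w(z)|\le|\hat z|^nM_w(1)$ entrywise, which is the first claim.

Since $\|M_w(e^\zeta)\|\asymp|e^{\ell_n(\omega,\zeta)}|$, taking a small fixed imaginary $\zeta$ in \eqref{eq:taylor} gives the bound on $V_n$. For $\zeta<0$ we have $M_w(e^\zeta)\le e^{n\zeta}M_w(1)$ entrywise, and a small fixed $\zeta$ gives the bound on $T_n$.
\end{proof}

\subsection{The model}
For large $N$ and small real $t$ put
\[
\mu_t=(1-\alpha)\nu+\alpha\nu^{*N}+t\kappa,\qquad\vartheta=2\pi/N .
\]
The support of $\nu^{*N}$ contains that of $\kappa$, so $\mu_t$ is an admissible probability measure.

Let $z_k$ be the $N$ roots of $z^{N-1}(z-1+\alpha)=\alpha$. They satisfy $0<|z_k|\le1$. They are simple, because the critical points of the left side lie in $[0,1-\alpha)$, where it is not positive. So there are $\beta_k\ne0$ with
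\[
\frac1{1-(1-\alpha)\mathsf x-\alpha\mathsf x^N}=\sum_k\frac{\beta_k}{1-z_k\mathsf x}.
\]
Let $\be^*=(\beta_k)$, let $\be$ be the column of ones, and put
\[
\bP_t=\operatorname{diag}(z_k\nu)+t\kappa\,\be\be^* .
\]
This is a kernel for small $t$. We have $\be^*(1-\bP_0)^{-1}\be=(1-\mu_0)^{-1}$, and expanding in $t$ shows that $\bP_t$ is a model of $\mu_t$.

Let $\bM^t$ be its cocycle, and let a dot denote the derivative at $t=0$. Then $\bM^0_w=\bigoplus_kM_w(z_k)$, and we call the $k$-th summand \emph{mode $k$}. The $(k,l)$ block of $\dot\bM_w$ is $\beta_lJ_w(z_k,z_l)$. Here $J_w(z,z')$ sums the crossing trajectories with one step weighted by $\kappa$, the earlier steps by $z\nu$ and the later steps by $z'\nu$. It is holomorphic near $(1,1)$, it does not depend on $N$, and $J_w(1,1)=\partial_\kappa M_w$.

\begin{lemma}\label{lem:R12}
For large $N$, the model $\bP_0$ satisfies (R1) and (R2). The roots can be indexed so that $z_0=1$ and $z_{\pm1}=\exp(\pm i\vartheta+O(N^{-2}))$, and so that $E_1$ is spanned by $\sfp(\omega)$ in mode $0$ and $E_2$ by the vectors $\sfp(\omega,z_{\pm1})$ in the modes $\pm1$.
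\end{lemma}

\begin{proof}
Fix a small $r>0$, independent of $N$. For $z=e^\zeta$ with $|\zeta|\le r$, the equation for the roots is
\[
N\zeta+F(\zeta)=2\pi ik,\qquad k\in\ZZ,\qquad F(\zeta)=\log\frac{e^\zeta-1+\alpha}{\alpha}-\zeta .
\]
The function $F$ is holomorphic, real on the real axis, and vanishes at $0$. For large $N$ there is at most one solution $\zeta_k$ for each $k$, and there is one for $k=0,\pm1$. We have $\zeta_k=ik\vartheta(1+O(1/N))$. Taking real parts in the equation gives $\Re\zeta_k=O(|\zeta_k|^2/N)$. By \eqref{eq:taylor},
\[
\Re\ell_n(\omega,\zeta_k)-\ell_n(\omega)=-k^2\vartheta^2\big(V_n(\omega)+O((r+1/N)n)\big).
\]
By Lemma~\ref{lem:TV}, the error in the bracket is at most $\frac14V_n+C$ if $r$ is small and $N$ large. So, up to bounded terms, the right side lies between $-\frac54\vartheta^2V_n$ and $-\frac34\vartheta^2V_n$ for $k=\pm1$, and is at most $-3\vartheta^2V_n$ for $|k|\ge2$.

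In these modes, the annihilator of $\sfv(\omega,z_k)$ grows at most like $e^{\ell_n-cn}$, with $c$ independent of $N$. The other roots satisfy $|1-z|\ge r/2$, and by Lemma~\ref{lem:TV} their modes obey the same bound. So for large $N$ there are gaps of index $1$ and $3$ at the levels $\ell-\frac12\vartheta^2V$ and $\ell-2\vartheta^2V$. The components of $\mathbf r_a$ and $\mathbf g_a$ in mode $0$ are $\beta_0r_a$ and $g_a$, so (R2) follows from Corollary~\ref{cor:gap1}.
\end{proof}

At $t=0$ condition (R3) fails, since every $\bp(\omega')$ lies in mode $0$. The next result shows that it holds at first order in $t$.

\begin{prop}\label{prop:regular}
For every large $N$ and all sufficiently small $t\ne0$, the model $\bP_t$ is regular on $\cC$.
\end{prop}

\begin{proof}
Conditions (R1) and (R2) are open, and $\bp^t$, $\bv^t$ and $\pi_2^t$ are holomorphic in $t$. We prove (R3). Below $k=\pm1$, $z=z_k$, and the constants in $O(\cdot)$ depend neither on $N$ nor on $\omega$.

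By Lemma~\ref{lem:kappa}, $\cC$ contains closed words $\gamma_1^L,\gamma_2^L$ for which the numbers $\mathsf c_j=c_\kappa(\gamma_j)$ are distinct. For each letter $a\in\cC$ and $j=1,2$, fix a point $\omega^{a,j}$ whose letter at time $0$ is $a$, and whose past is the infinite repetition of $\gamma_j^L$ followed by a finite word.

\emph{Step 1: the mode $k$ of $\dot\bp$.} Call it $q_k(\omega)$. Differentiate the invariance of the line $E_1$ along $w=\omega_0\cdots\omega_n$. Since $\bp^0=\sfp$ lies in mode $0$,
\begin{equation}\label{eq:q}
q_k(\omega)M_w(z)+\beta_k\,\sfp(\omega)J_w(1,z)=e^{\ell_n(\omega)}q_k(\sigma^n\omega).
\end{equation}
At the periodic point of $\gamma=\gamma_j$ this gives
\[
q_k=\beta_k\,\sfp\,J_\gamma(1,z)\big(\lambda_\gamma(\nu)-M_\gamma(z\nu)\big)^{-1}.
\]
As $z\to1$, the inverse equals $\sfv\sfp/((1-z)\partial_\nu\lambda_\gamma)+O(1)$. Also $\sfp J_\gamma(1,1)\sfv=\partial_\kappa\lambda_\gamma$. By \eqref{eq:c},
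\begin{equation}\label{eq:resonance}
q_k=\beta_k\Big(\frac{\mathsf c_j}{1-z}\,\sfp+O(1)\Big).
\end{equation}
By \eqref{eq:q} this form is preserved along a fixed finite word. So \eqref{eq:resonance} holds at each $\omega^{a,j}$.

\emph{Step 2: one vector in $E_2$.} Let $\omega\in X_\cC$ and $a=\omega_0$. Put
\[
x^t=\frac{\bp^t(\omega^{a,1})}{\sfp(\omega^{a,1})\sfv(\omega)}-\frac{\bp^t(\omega^{a,2})}{\sfp(\omega^{a,2})\sfv(\omega)},\qquad y^t(\omega)=x^t\pi_2^t(\omega).
\]
The denominators are $\asymp1$. The vector $x^0$ lies in mode $0$ and annihilates $\sfv(\omega)$. So $y^0=0$, and $\dot y=\dot x\,\pi_2^0+x^0\dot\pi_2$ lies in $E_2^0(\omega)$. The $k$-th coordinate of a vector is the pairing of its mode $k$ with $\sfv(\omega,z)=\sfv(\omega)+O(|1-z|)$. By \eqref{eq:resonance}, the $k$-th coordinate of $\dot x\,\pi_2^0$ is $\beta_k((\mathsf c_1-\mathsf c_2)/(1-z)+O(1))$.

For the other term, differentiate $x^0\pi_2^t(\omega)\bM^t_n=x^0\bM_n^t\pi_2^t(\sigma^n\omega)$:
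\[
x^0\dot\pi_2(\omega)\bM_n^0=x^0\dot\bM_n\pi_2^0(\sigma^n\omega)+x^0\bM_n^0\dot\pi_2(\sigma^n\omega).
\]
We have $\|x^0\bM_n^0\|\le C\theta^ne^{\ell_n(\omega)}$ and $\ell(\cdot,\zeta_k)=\ell+O(1/N)$. Take the $k$-th coordinate, divide by $e^{\ell_n(\omega,\zeta_k)}$ and let $n\to\infty$. The last term disappears, and the $k$-th coordinate of $x^0\dot\pi_2$ is
\[
\beta_k\sum_{n\ge0}e^{-\ell_{n+1}(\omega,\zeta_k)}\,x^0M_{\omega_0\cdots\omega_n}(1)\,J_{\omega_n\omega_{n+1}}(1,z)\,\sfv(\sigma^{n+1}\omega,z)=\beta_k\,O(1).
\]
Since $|1-z|\asymp1/N$, the two coordinates of $\dot y(\omega)$ are
\begin{equation}\label{eq:ydot}
\beta_{\pm1}\,\frac{\mathsf c_1-\mathsf c_2}{1-z_{\pm1}}\,\big(1+O(1/N)\big).
\end{equation}

\emph{Step 3: a second vector.} The function $T$ is bounded and $T_n\ge cn-C$. So for each $\omega$ there is $n\le CN$ with $\vartheta\,T_n(\sigma^{-n}\omega)=\frac\pi2+O(1/N)$. Put
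\[
\tilde y^t(\omega)=y^t(\sigma^{-n}\omega)\,\bM_n^t(\sigma^{-n}\omega).
\]
The cocycle sends $\bp^t$ of a past to a multiple of $\bp^t$ of the extended past. Hence $\tilde y^t$, like $y^t$, is a combination of vectors $\bp^t(\omega')\pi_2^t(\omega)$ with $\omega'_0=\omega_0$.

The coordinates of the derivative of $\tilde y^t$ are those in \eqref{eq:ydot}, multiplied by $e^{\ell_n(\sigma^{-n}\omega,\zeta_{\pm1})}$. By \eqref{eq:taylor}, the quotient of these two factors is $-1+O(1/N)$. Now fix a large $N$. The derivatives of $y^t$ and $\tilde y^t$ then have a determinant that is bounded away from $0$, uniformly in $\omega$. The vectors $y^t/t$ and $\tilde y^t/t$ converge to them uniformly. So for small $t\ne0$ they span $E_2^t(\omega)$ for every $\omega$.

\emph{Step 4: the functionals.} Repeat Steps 1--3 with columns in place of rows and with time reversed, using futures that end in the repetition of $\gamma_j^L$. The relevant block of $\dot\bM_w$ is now $\beta_0J_w(z,1)$. As $J_w(z,1)=\partial_\kappa M_w+O(|1-z|)$ for a fixed word, we get \eqref{eq:resonance} and \eqref{eq:ydot} with the same numbers $\mathsf c_j$, up to non-zero normalizing factors. This proves the second half of (R3).
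\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

This section assembles the previous results. After mixing $\nu$ with a small multiple of $\delta_o$, we may assume $\nu(o)>0$. Take $\alpha<\eps/4$. Choose $N$, and then $t\ne0$, so that Proposition~\ref{prop:regular} applies to all of the finitely many large components. Put $\mu=\mu_t$. It is symmetric if $\nu$ is. Lemma~\ref{lem:criterion} and Proposition~\ref{prop:count} give (2).

\smallskip\noindent\emph{Proof of (1).} We have $\|\mu-\nu\|_{\ell^1}\le2\alpha+|t|\|\kappa\|_{\ell^1}<\eps$ for small $t$. The Green function of $\mu_0$ is $\sum u_n\nu^{*n}$, where $u_n$ is the renewal sequence of the law $(1-\alpha)\delta_1+\alpha\delta_N$ on the integers. It is positive and has a positive limit, so $d_{\mu_0}-d_\nu$ is bounded.

For $x\in\Gamma$, let $\varphi(r)$ be the logarithm of the Green function of $e^r\mu_0$ at $x$. It is convex, and $\varphi(r_0)\le C$ for some $r_0>0$ and $C$ independent of $x$. Hence, for $0<r<r_0$,
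\[
\varphi(r)\le(1-r/r_0)\varphi(0)+C,\qquad\varphi(-r)\ge(1+r/r_0)\varphi(0)-C .
\]
Take $r<\eps r_0$, and $t$ so small that $e^{-r}\mu_0\le\mu\le e^r\mu_0$. This gives $|d_\mu-d_\nu|\le\eps d_\nu+C$.

\smallskip\noindent\emph{Proof of (3).} Let $\mu'$ be a probability measure on $\Omega$ close to $\mu$. It is admissible and $\mu'(o)>0$. We build a model of $\mu'$ with the same $\rho$.

Write each $h\in\Omega$ as $s_0\cdots s_j$ with $j\ge1$ and $|s_i|\le1$. Choose $t_h\in\CC$ with $t_h^{j+1}=\mu'(h)-\mu(h)$. For each $h$, add $j$ new coordinates to $\bP_t$, with the following entries: $t_h\delta_{s_0}\be$ from the old coordinates to the first new one, $t_h\delta_{s_i}$ from the $i$-th new one to the next, and $t_h\delta_{s_j}\be^*$ from the last new one back to the old coordinates. Extend $\be$ and $\be^*$ by zero.

Eliminating the new coordinates adds $(\mu'-\mu)\be\be^*$ to $\bP_t$, so the enlarged kernel is a model of $\mu'$. As $\mu'\to\mu$ it converges to $\bP_t\oplus0$, whose cocycle is $\bM^t\oplus0$. That model is regular on every large component, and regularity is open. Lemma~\ref{lem:criterion} and Proposition~\ref{prop:count} apply to $\mu'$. \qed

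\end{document}
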